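# The sharp Furstenberg estimate for cinematic curves and for restricted projections in $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a $(u,v)$-Furstenberg set of circles, or of any smooth cinematic family of curves, has Hausdorff dimension at least
$$\min\Big\{u+v,\ \frac{3u+v}{2},\ 2u+\frac v3,\ u+1\Big\}.$$
This proves the circular Furstenberg conjecture of Green, Harris, Ou, Ren and Tammen, and exceeds the conjectured bound throughout the range that was open. For parabolas and sine waves the estimate is sharp for all $(u,v)$. We also prove the sharp exceptional set estimates for restricted projections onto lines and onto planes in $\mathbb R^3$.

## 1. Introduction

Throughout, $\dim$ is Hausdorff dimension, $0<u\le1$ and $0<v\le3$.

A *cinematic family* consists of the graphs $\Gamma_z=\{(t,f(z,t))\}$, where $f$ is smooth on an open subset of $\mathbb R^3\times\mathbb R$ and $\det\partial_z(f,f_t,f_{tt})\ne0$. Examples are circular arcs, the parabolas $z_0+z_1t+z_2t^2$, and the sine waves $z_0+z_1\cos t+z_2\sin t$. A set $F\subset\mathbb R^2$ is a *$(u,v)$-Furstenberg set* for the family if $\dim(F\cap\Gamma_z)\ge u$ for a set of $z$ of dimension at least $v$.

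**Previous results.** For lines, Ren and Wang [RW], building on Orponen and Shmerkin [OS2], proved the sharp bound $\min\{u+v,(3u+v)/2,u+1\}$. For circles, Wolff [W2] treated $u=1$, Liu [L] proved the bound $u+v/3$, and Fässler, Liu and Orponen [FLO] proved $u+\min\{u,v\}$. Zahl [Z] extended the last bound to cinematic families. Green, Harris, Ou, Ren and Tammen [GHORT] improved these bounds for large $u$ and $v$. For circles and sine waves they conjectured that
$$\dim F\ge\min\{u+v,\ (5u+v)/3,\ u+1\}.\tag{1.1}$$
Xie [X] recently proved (1.1) for $2u+v\ge3$, leaving the range $u<v<3-2u$ open.

Now let $\gamma:[0,1]\to S^2$ be smooth with $\det(\gamma,\gamma',\gamma'')\neq0$. Let $\Pi^1_t$ and $\Pi^2_t$ be the orthogonal projections onto $\mathbb R\gamma(t)$ and $\gamma(t)^\perp$. For a Borel set $A\subset\mathbb R^3$ with $\dim A=v$, and $0\le s\le\min\{k,v\}$, put
$$e_k(s)=\dim\{t:\dim\Pi^k_tA<s\}.$$
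The known bounds for lines are $e_1(s)\le s$ [PYZ], $e_1(s)\le\max\{0,1+(s-v)/2\}$ [GGM], and $e_1(v/3)=0$ [H]. For planes, $e_2(s)\le\max\{0,1+s-v\}$ [G+]. It was conjectured in [GHORT] that $e_1(s)\le\max\{0,(3s-v)/2\}$.

**New results.** Define
$$\alpha_1(u,v)=\min\Big\{v,\frac{v+u}2,\frac v3+u,1\Big\},\qquad \alpha_2(u,v)=\min\Big\{v,\frac{2v}3+u,\frac{v+u+1}2,2\Big\}.$$

**Theorem 1.** *Every $(u,v)$-Furstenberg set of circles, or of a cinematic family, has dimension at least $u+\alpha_1(u,v)$. For parabolas and sine waves this value is attained for every $(u,v)$.*

This implies (1.1), and is strictly stronger whenever $u<v<3-2u$. For $v=1$ and $u\ge1/3$ it gives the bound $(3u+1)/2$ conjectured by Liu [L]. For circles, Theorem 1 is sharp outside the range $3u<v<3-3u$, and so for all $v$ when $u\ge1/2$. Inside that range we do not know whether circles obey a better bound than parabolas.

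**Theorem 2.** *We have*
$$e_1(s)\le\max\Big\{0,\ s-\frac v3,\ 2s-v\Big\},\qquad e_2(s)\le\max\Big\{0,\ s-\frac{2v}3,\ 2s-v-1\Big\}.$$
*When $\gamma$ is an arc of a small circle, neither bound can be improved for any $(s,v)$.*

Both theorems follow from a discretized one. After localizing and rescaling $t$, we may assume that $t\in[0,1]$ and that $z$ lies in a closed ball $U$ on which the maps $z\mapsto(f,f_t,f_{tt})(z,t)$ are uniformly bi-Lipschitz. A nonempty $\delta$-separated set $P$ is a *$(\delta,s,C)$-set* if $|P\cap B(x,\rho)|\le C\rho^s|P|$ for all $x$ and all $\rho\ge\delta$. We write $|\cdot|_\delta$ for the $\delta$-covering number.

**Theorem 3.** *For every $\epsilon>0$ there is $\eta>0$ such that the following holds for small dyadic $\delta$. Let $P\subset U$ be a $(\delta,v,\delta^{-\eta})$-set. For $z\in P$ let $\Theta(z)\subset[0,1)\cap\delta\mathbb Z$ be a $(\delta,u,\delta^{-\eta})$-set with $M$ elements. Then, with $z$ ranging over $P$ and $t$ over $\Theta(z)$,*
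$$|\{(t,f(z,t))\}|_\delta\ge M\delta^{\epsilon-\alpha_1(u,v)},\qquad |\{(t,f(z,t),f_t(z,t))\}|_\delta\ge M\delta^{\epsilon-\alpha_2(u,v)}.$$

**Method.** We record in one function $H(r;a_0,a_1,a_2)$ the entropy of $(t,f,f_t,f_{tt})$ at the scales $\delta^r,\delta^{a_0},\delta^{a_1},\delta^{a_2}$. The Ren–Wang theorem, our only deep input, gives a differential inequality for $H$. It says roughly that each derivative of $f$ carries $u$ more dimensions than the next. Most of the paper integrates this inequality when the dimension of $\Theta(z)$ varies from scale to scale.

The use of Lipschitz limits of multi-parameter branching functions follows Cohen, Pohoata and Zakharov [CPZ]. Inequality (3.1) below is a form of the induction on scales in [OS1]. Applying a planar theorem inside anisotropic boxes is inspired by [GLYZ].

## 2. The entropy function

### 2.1. Submodular functions

For $a=(a_0,a_1,a_2)$ define the *level* $\operatorname{lev}a=\max\{a_0-a_1,\ a_1-a_2,\ 0\}$. Vectors are ordered coordinatewise, with minimum $\wedge$ and maximum $\vee$. We write $\mathbf e_j$ for the coordinate vectors and $\mathbf 1=(1,1,1)$. Consider the convex cone
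$$\mathcal D=\{(r;a):\ 0\le a_0-a_1\le r,\quad 0\le a_1-a_2\le r\}.$$
For $j=0,1$, *face $j$* is the part of $\mathcal D$ where $a_j-a_{j+1}=r$. The *wall* is the intersection of these two faces.

Let $H$ be Lipschitz on $\mathcal D$, with first partial derivatives in $[0,1]$ and all mixed second derivatives $\le0$ as distributions. Let $H^n\to H$ be mollifications obtained by averaging over small translations into $\mathcal D$. They have the same properties.

**Lemma 4.** *After passing to a subsequence, the functions $H_i=\limsup_n\partial_iH^n$, for $i\in\{r,0,1,2\}$, satisfy the following.*

*(a) If $w\le w'$ have the same $i$-th coordinate, then $H_i(w)\ge H_i(w')$. The increment of $H$ along a segment in direction $i$ is at most the integral of $H_i$.*

*(b) At almost every point of each face, and of the wall, $\nabla H^n$ converges to $(H_i)$, and $H$ is differentiable relative to $\mathcal D$ with this gradient.*

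*(c) The gradient on the wall is an $L^1_{\rm loc}$ limit of the gradients on generic parallel planes in either face.*

*Proof.* Part (a) follows from the smooth case and Fatou's lemma.

The wall is spanned by $A=(0;1,1,1)$ and $B=(1;1,0,-1)$. Call the planes parallel to it *leaves*. For smooth $H$,
$$\partial_AH_r+\partial_BH_1+2\partial_{A+B}H_2=H_{r0}+2H_{r1}+3H_{r2}+H_{01}+4H_{02}+H_{12}.$$
All terms on the right are nonpositive. Integrate against a cutoff on a leaf, and integrate by parts on the left. This shows that every mixed derivative of $H^n$ is bounded in $L^1_{\rm loc}$ of each leaf, uniformly in $n$ and locally uniformly in the leaf.

Two leaves at distance $d$ differ by a translation of size $O(d)$ that fixes the $i$-th coordinate. After this translation, the restrictions of $\partial_iH^n$ to them differ by $O(d)$ in $L^1_{\rm loc}$. Since $\nabla H^n$ converges in $L^1_{\rm loc}(\mathcal D)$, it therefore converges in $L^1_{\rm loc}$ of every leaf, and the limit depends continuously on the leaf. This gives (c), and almost everywhere convergence along a subsequence.

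It also shows that the difference quotients of $H$ in each direction pointing into $\mathcal D$ converge in $L^1_{\rm loc}$ of each leaf, with error $O(\epsilon)$ against the traces translated as above. By continuity of translations in $L^1$, along a sequence of step sizes they converge almost everywhere, in all rational directions, to the linear function with gradient $(H_i)$.

For differentiability at all step sizes, we also use (a). In the smooth case the oscillation of $\partial_iH^n$ over a coordinate box of side $\epsilon$ transverse to direction $i$ is controlled by monotone paths of length $O(\epsilon)$. By the bound on the mixed derivatives, its integral along a leaf is $O(\epsilon)$. This oscillation decreases with $\epsilon$, so in the limit it tends to zero almost everywhere. Together with Lebesgue differentiation along the leaf, this makes almost every point of the leaf a Lebesgue point of $\nabla H$ relative to $\mathcal D$. A Lipschitz function is differentiable at such points. ∎

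Below, *generic* means outside a null set, chosen by Fubini's theorem so that the relevant almost everywhere statements hold on the segments or planes in use.

### 2.2. The limit of a sequence of configurations

Suppose that Theorem 3 fails. Take a sequence of counterexamples with fixed $\epsilon$, with $\delta=2^{-N}\to0$ and $\eta\to0$. Put $\Omega=\{(z,t):z\in P,\ t\in\Theta(z)\}$.

Let $[y]_x$ be $y$ rounded down to a multiple of $2^{-\lfloor xN\rfloor}$, and let $t_r=[t]_r$. An *observable* is a finite tuple of the functions $z$, $t_r$ and $[\partial_t^jf(z,t_r)]_x$, where $j\le2$ and $r\ge0$, $x$ are rational.

We first make the observables uniform. Given $K$ of them, pigeonholing gives $\Omega_1\subset\Omega$ of density $c\ge(1+\log_2|\Omega|)^{-K}$, and numbers $n_i$, such that each fibre of the $i$-th observable meeting $\Omega_1$ has between $n_i$ and $2n_i$ elements of $\Omega$. Repeatedly delete from $\Omega_1$ any fibre with fewer than $cn_i/(2K)$ remaining elements. At most half of $\Omega_1$ is deleted.

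Let $K\to\infty$ slowly and pass to a subsequence. We obtain subsets of $\Omega$ of density $\delta^{o(1)}$ on which each observable $Y$ takes $\delta^{-h(Y)+o(1)}$ values, with fibres of equal size up to $\delta^{o(1)}$. Thus $h$ is a limit of normalized Shannon entropies. Write $h(Y\mid Y')=h(Y,Y')-h(Y')$, and define
$$X(r;a)=\big(t_r,\ [f(z,t_r)]_{a_0},\ [f_t(z,t_r)]_{a_1},\ [f_{tt}(z,t_r)]_{a_2}\big),$$
$$H(r;a)=h(X(r;a)),\qquad \sigma(r)=h(t_r\mid z).$$

Let $(r;a)\in\mathcal D$, and suppose that the $j$-th derivatives of two curves differ by $O(\delta^{a_j})$ at $t$, for $j=0,1,2$. Then their parameters differ by $O(\delta^{a_2})$. By Taylor's theorem the same bounds hold at every $t'$ with $|t-t'|\lesssim\delta^r$. So for $r'\ge r$ the observables $X(r';a)$ and $(t_{r'},X(r;a))$ determine each other up to $O(1)$ choices, and
$$H(r';a)-H(r;a)=h(t_{r'}\mid X(r;a)).\tag{2.1}$$
This lies in $[0,r'-r]$ and is nonincreasing in $a$. Submodularity of entropy also gives
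$$H(r;a)+H(r;b)\ge H(r;a\wedge b)+H(r;a\vee b).\tag{2.2}$$
Hence $H$ extends to a function on $\mathcal D$ of the kind considered in §2.1. Likewise $\sigma$ extends to a nondecreasing 1-Lipschitz function on $[0,\infty)$ with $\sigma(0)=0$. The hypotheses of Theorem 3 give
$$H(0;m\mathbf 1)\ge vm,\qquad \sigma(m)\ge um\quad(0\le m\le1),\qquad M=\delta^{-\sigma(1)+o(1)}.\tag{2.3}$$

### 2.3. The local inequality

We use the following result.

**Theorem** ([RW, Theorem 4.1]). *Given $s\in(0,1]$, $\theta\in(0,2]$ and $\nu>0$, there is $\eta'>0$ such that the following holds for small dyadic $\rho$. Suppose that each square in a $(\rho,\theta,\rho^{-\eta'})$-set of dyadic $\rho$-squares in $[0,1)^2$ is assigned a $(\rho,s,\rho^{-\eta'})$-set of $\sim M'$ dyadic $\rho$-tubes meeting it. Then the total number of tubes is $\gtrsim M'\rho^{\nu-\min\{\theta,(\theta+s)/2,1\}}$.*

**Lemma 5.** *For $j=0,1$, almost everywhere on face $j$ and almost everywhere on the wall,*
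$$\sigma'(r)>0\ \text{ and }\ H_{j+1}>0\quad\Longrightarrow\quad H_j\ge\min\{1,\ H_{j+1}+\sigma'(r)\}.\tag{L}$$

*Proof.* For fixed $r$, (L) is a closed condition on the gradient. By Lemma 4(c) it suffices to treat face $j$.

Fix a point in its relative interior at which $H$ and $\sigma$ are differentiable, $s=\sigma'>0$ and $H_{j+1}>0$. Let $\theta=H_j+H_{j+1}$. Take a small rational $\kappa>0$ and a rational point $(r;a)$ of the face within $o(\kappa)$ of the given point. We let $\delta\to0$ first, and then $\kappa\to0$.

Restrict to one fibre of $X(r;a)$ and fix a parameter $z_*$ occurring in it. With $D=f(z,\cdot)-f(z_*,\cdot)$, put
$$Q=\big(\delta^{-a_j}D^{(j)}(t_r),\ \delta^{-a_{j+1}}D^{(j+1)}(t_r)\big),\qquad \xi=\delta^{-r}(t_{r+\kappa}-t_r).$$
Both are bounded. Since $2r+a_2-a_j>\kappa$, Taylor's theorem gives
$$\delta^{-a_j}D^{(j)}(t_{r+\kappa})=Q_1+\xi Q_2+O(\delta^\kappa).\tag{2.4}$$

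Let $\rho\sim\delta^\kappa$ be dyadic. For $0\le x\le\kappa$, the points $Q$ are spread uniformly over $\delta^{-\theta x+o(\kappa)}$ cells of size $\delta^x$. So their $\rho$-cells form a $(\rho,\theta,\rho^{-o(1)})$-set.

These $\rho$-cells are the fibres of $X(r;a')$, where $a'=a+\kappa(\mathbf e_j+\mathbf e_{j+1})$. We have
$$h(t_{r+x}\mid X(r;a'))\ge h(t_{r+x}\mid z,t_r)=sx+o(\kappa).$$
So the values of $\xi$ in each cell form a $(\rho,s,\rho^{-o(1)})$-set. By (2.1) there are $M'=\rho^{-H_r+o(1)}$ of them, and we discard some to equalize their number.

To a cell and a value $\xi$ assign the tube through the cell on which $Q_1+\xi Q_2$ is constant up to $O(\rho)$. By (2.4), $X(r+\kappa;a+\kappa\mathbf e_j)$ determines this tube up to $O(1)$ choices. So there are at most $\rho^{-H_r-H_j-o(1)}$ tubes. The Ren–Wang theorem gives $H_j\ge\min\{\theta,(\theta+s)/2,1\}$. Since $H_j<\theta$, this is (L). ∎

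## 3. The comparison theorem

Fix a starting level $\tau\ge0$. The *$\tau$-chain* of $a$ is the increasing path
$$b(m)=\big(\min\{m+\tau,a_0\},\ m,\ \max\{m-\tau,a_2\}\big),$$
$$m\in J(a)=\big[\min\{a_1,a_2+\tau\},\ \max\{a_1,a_0-\tau\}\big].$$
Its points have level at most $\tau$. Its *bottom* $a^-$ is the largest such point below $a$, and its *top* $a^+$ is the smallest such point above $a$. With $r=\max\{\tau,\operatorname{lev}a\}$, we have $r-\tau\le|J(a)|\le2(r-\tau)$. Define
$$\Phi^\tau(a)=H(r;a)-H(r;a^+)+H(\tau;a^+).$$
This function is Lipschitz, and equals $H(\tau;\cdot)$ on points of level at most $\tau$. For $1\ge p_0\ge p_1\ge p_2\ge0$ define the *defect*
$$\Delta^\tau_p(a)=\min_{m\in J(a)}\big[\Phi^\tau(b(m))-p\cdot b(m)\big]-\big[\Phi^\tau(a)-p\cdot a\big].$$
It is continuous in $(a,p,\tau)$. Let $C(p;\tau,T)$ be the statement that $\Delta_p^\tau(a)\le0$ whenever $\operatorname{lev}a\le T$.

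**Theorem 6.** *If $u>0$, $\operatorname{lev}p\le u$, and $\sigma(r)-\sigma(\tau)\ge u(r-\tau)$ on $[\tau,T]$, then $C(p;\tau,T)$ holds.*

*Proof of Theorem 3, assuming Theorem 6.* Choose $\lambda$ so that the numbers
$$p_j=\min\{1,\max\{0,\lambda-ju\}\},\qquad j=0,1,2,\tag{$*$}$$
have sum $v$. Then $\operatorname{lev}p\le u$, $p_0=\alpha_1(u,v)$ and $p_0+p_1=\alpha_2(u,v)$.

For $a=(1,0,0)$ or $(1,1,0)$, the $0$-chain is $m\mathbf 1$ with $0\le m\le1$. Theorem 6 and (2.3) give $\Phi^0(a)\ge p\cdot a$. By (2.1), $H(1;\mathbf 1)-H(0;\mathbf 1)\ge\sigma(1)$. Hence $H(1;a)\ge\sigma(1)+p\cdot a$. This contradicts the choice of the counterexamples. ∎

We record two properties of chains.

**Cutting.** Let $b$ lie on the chain of $a$. The chains of $a\wedge b$ and $a\vee b$ are the parts of this chain below and above $b$, and
$$\Phi^\tau(a)+\Phi^\tau(b)\ge\Phi^\tau(a\wedge b)+\Phi^\tau(a\vee b).\tag{3.1}$$
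To see this, apply (2.2) at the level $r$ of $a$. Then use that $H(r;e)-H(r;e^+)$ is nondecreasing in $r$, by (2.1).

**Nesting.** Let $\tau\le\tau'$ and let $a'$ lie on the $\tau'$-chain of $a$. The $\tau$-chain of $a'$ is part of that of $a$, and
$$\Phi^\tau(a)-\Phi^\tau(a')\ge\Phi^{\tau'}(a)-\Phi^{\tau'}(a').\tag{3.2}$$
We may assume $\operatorname{lev}a>\tau'$, since otherwise $a'=a$. Put $k=H(\tau';a^+)-H(\tau;a^+)$, where $a^+$ is the top of the $\tau$-chain. The monotonicity of (2.1) gives $\Phi^\tau(a)\ge\Phi^{\tau'}(a)-k$ and $\Phi^\tau(a')\le\Phi^{\tau'}(a')-k$, which proves (3.2). In particular,
$$C(p;\tau,\tau')\ \text{ and }\ C(p;\tau',T)\quad\Longrightarrow\quad C(p;\tau,T).\tag{3.3}$$

Call $p$ *good* if the conclusion of Theorem 6 holds whenever its hypothesis holds with some $u>\operatorname{lev}p$. By continuity, it suffices to show that every $p$ with $1>p_0>p_1>p_2>0$ is good.

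**Normalization.** Translation by $-\tau(1;1,0,-1)$ preserves the equations of the faces and the wall, and moves level $\tau$ to level $0$. In proofs we use it to assume $\tau=0$ and $\sigma(0)=0$, and we drop the superscript. The gaps $a_j-a_{j+1}$ may then be negative. All points constructed below stay in the translated domain.

## 4. Intervals on which $\sigma'$ is mostly large

**Lemma 7.** *Let $s>0$ with $s\ge\operatorname{lev}p$. Put $\kappa=\min\{1-p_0,\ s-\operatorname{lev}p\}$ and $N(r)=|[\tau,r]\cap\{\sigma'<s\}|$. If $\operatorname{lev}a\le T$, then*
$$\Delta^\tau_p(a)\le\max_{\tau\le r\le T}\big[4N(r)-\kappa(r-\tau)\big].$$

*Proof.* Let $\tau=0$. Among the points of level at most $T$ in a large cube centred at $0$, choose $a$ maximizing $\Delta_p$, with the largest possible coordinate sum. We may assume $R=\operatorname{lev}a>0$.

If $a_2<a_1$, raising $a_2$ slightly keeps $a^+$ fixed, does not raise the level, and does not enlarge the chain. The same holds for raising $a_1$ if $a_0-a_1>a_1-a_2$. For the corresponding index $k\in\{1,2\}$ and small $\epsilon>0$, the choice of $a$ gives
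$$H(R;a+\epsilon\mathbf e_k)-H(R;a)\ge\Phi(a+\epsilon\mathbf e_k)-\Phi(a)>p_k\epsilon.\tag{4.1}$$

For $0\le r\le R$, let $a(r)$ be the largest point below $a$ of level at most $r$:
$$a_2(r)=a_2,\qquad a_1(r)=\min\{a_1,a_2+r\},\qquad a_0(r)=\min\{a_0,a_1(r)+r\}.$$
The path $(r;a(r))$ consists of segments of three kinds:

- in face $0$, with $a'(r)=(1,0,0)$, for which we take $k=1$;
- in face $1$, with $a'(r)=(0,1,0)$, for which we take $k=2$;
- in the wall, with $a'(r)=(2,1,0)$, for which we take $k=2$.

In each case (4.1) holds. By Lemma 4(a), $H_k(R;a+\epsilon\mathbf e_k)>p_k$ for a set of $\epsilon$ of positive measure in every right neighbourhood of $0$. This inequality persists when the other coordinates are lowered. So each segment is a limit of generic parallel segments, in the same face or in the wall, on which $H_k>p_k$.

On these segments, Lemma 4(a) also gives
$$\frac d{dr}\big[H(r;a(r))-H(r;a^+)-p\cdot a(r)\big]\ge\sum_j(H_j-p_j)\,a_j'(r).$$
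The right side is always at least $-3$. Where $\sigma'\ge s$ it is at least $\kappa$, by (L), applied twice on the wall. Integrating gives
$$\Phi(a)-p\cdot a\ge\Phi(a^-)-p\cdot a^-+\kappa R-4N(R).\qquad∎$$

## 5. The extreme case

**Proposition 8.** *Every $p=(1,p_1,0)$ is good.*

Here $u>\operatorname{lev}p\ge1/2$. Take $u'\in(\operatorname{lev}p,u)$. The Lipschitz function $r\mapsto\min_{r'\in[r,T]}(\sigma(r')-u'r')$ is larger at every $r>\tau$ than at $\tau$. Hence the points $\tau'$ with $\sigma(r)-\sigma(\tau')\ge u'(r-\tau')$ on $[\tau',T]$ have positive measure in every right neighbourhood of $\tau$.

By continuity in $\tau$, and after renaming $u'$ as $u$, we may therefore assume that $\tau=0$ is a Lebesgue point of $\sigma'$, that $\sigma'(0)>1/2$, and that
$$S(r):=\sigma(r)-r/2\ge(u-\tfrac12)r\ge|p_1-\tfrac12|\,r\qquad(0\le r\le T).\tag{5.1}$$
In this section $x,y,z$ are real numbers. Put
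$$\psi(m)=H(0;m\mathbf 1)-\tfrac32m,\qquad \underline\psi(z,x)=\min_{[z,x]}\psi.$$

### Step 1. Functions on the wall

Parametrize the wall by pairs $(x,z)$ with $x\ge z$. The corresponding point is $(r;x,y,z)$, where $y=(x+z)/2$ and $r=(x-z)/2$. Define
$$R(x,r)=\int_0^rH_r(\rho;x,x-\rho,x-2\rho)\,d\rho.$$
This is nonincreasing in $x$ and Lipschitz in $r$, so it is differentiable almost everywhere by Stepanov's theorem. On the wall put
$$\hat H=H-R,\qquad G=\hat H-x-\frac y2-S(r),$$
$$q=H_2,\qquad \hat c=1-H_0+\partial_xR,\qquad c=\max\{\hat c,0\},$$
where $\partial_xR$ is taken at fixed $r$. Then $c\le1-H_0$, $G(m,m)=\psi(m)$, and $|G-\underline\psi|\lesssim x-z$.

The function $G$ is Lipschitz in $z$. In $x$ it is the sum of a Lipschitz function and a nondecreasing one. Almost everywhere, with $\sigma'=\sigma'(r)$,
$$G_x=-\hat c+\tfrac12(H_1-\sigma'),\qquad G_z=q-\tfrac12(1-H_1-\sigma').\tag{5.2}$$
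By (L),
$$q>0\ \Rightarrow\ H_1\ge\sigma',\qquad\qquad c>0\ \Rightarrow\ H_1\le1-\sigma'.\tag{5.3}$$

By Lemma 4(a), *$q$ is nonincreasing in $x$*. Also, off a null set, *$\hat c$ is nondecreasing in $z$*. Indeed, for smooth $H$ its derivative in $r$ at fixed $x$ is
$$H_{01}+2H_{02}+H_{r1}+H_{r2}\le0.$$
For general $H$, integrate this monotonicity in $x$, pass to the limit from $H^n$ by Lemma 4(b), and differentiate in $x$.

We also need an integrated form. For smooth $H$ and $y<m<x$,
$$\hat H(x,z)-\hat H(m,z)-\frac12\int_m^xH_1(x',z)\,dx'=\int_m^x(1-\hat c)(x',z)\,dx'$$
$$\ge\int_m^x(1-\hat c-q)(x',2m-x')\,dx'=\hat H(x,2m-x)-\hat H(m,m).$$
The inequality between the outer expressions passes to the limit for generic $x,z,m$. If $q(x,z)>0$, then (5.3) turns it into
$$G(x,z)\ge G(m,z)+G(x,2m-x)+S(x-m)-\psi(m).\tag{5.4}$$

### Step 2. A vector field

Let $V=-q\,\partial_x+c\,\partial_z$. We claim that almost everywhere
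$$VG\le\tfrac32qc.\tag{5.5}$$
By (5.2),
$$VG\le2qc-\tfrac12q(H_1-\sigma')-\tfrac12c(1-H_1-\sigma').$$
If $qc=0$, the claim follows from (5.3). If $qc>0$ and $\sigma'=0$, the subtracted terms total at least $\frac12\min\{q,c\}\ge\frac12qc$. If $qc>0$ and $\sigma'>0$, then (L) gives $q+\sigma'\le H_1\le1-c-\sigma'$, so they total at least $\frac12(q^2+c^2)$. This proves (5.5).

Next we claim that almost everywhere
$$q(x,z)>0\ \Rightarrow\ \psi'(z)\ge\tfrac32q(x,z),\qquad c(x,z)>0\ \Rightarrow\ \psi'(x)\le-\tfrac32c(x,z).\tag{5.6}$$
Take generic levels $\rho\to0$ with $\sigma'(\rho)\ge1/2$. On the wall at such a level, (L) gives
$$H_0+H_1+H_2\ge\tfrac32(1+H_2)\ \text{ if }H_2>0,\qquad H_0+H_1+H_2\le\tfrac32H_0\ \text{ if }H_0<1.$$
The sum on the left is the derivative of $m\mapsto H(\rho;m+\rho,m,m-\rho)$, so it converges weakly to $\psi'+3/2$. By monotonicity, $H_2(z+2\rho,z)\ge q(x,z)$ and $H_0(x,x-2\rho)\le1-c(x,z)$. Letting $\rho\to0$ proves (5.6).

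### Step 3. From face 1 to the wall

Let $a=(x,z+r,z)$, with $x>z$ generic and $r\ge r_0:=(x-z)/2$. Suppose that $H_2(r;a)>0$. For almost every $\rho\in[r_0,r]$, Lemma 4(a) and (L) give
$$\frac d{d\rho}\big[H(\rho;x,z+\rho,z)-H(\rho;a^+)\big]\ge H_1\ge\sigma'(\rho).$$
Also $R(x,r_0)\ge H(r_0;a^+)-H(0;a^+)$. Therefore
$$\Phi(a)-a_0-a_1/2\ge G(x,z)+S(r).\tag{5.7}$$
If $x\le z$, the same calculation with $r_0=0$ gives (5.7) with $H(0;x,z,z)-x-z/2$ in place of $G(x,z)$.

### Step 4. The main estimate

Call a wall point *active* if $q>0$ or $c>0$. For $0<\rho\le T$ consider two statements.

- **W($\rho$):** $G\ge\underline\psi$ at almost every active point of level at most $\rho$.
- **K($\rho$):** at almost every point of level at most $\rho$ with $q>0$, we have $\psi(m)>\psi(z)$ for all $m\in(z,y]$.

We prove W($T$) by alternating between them.

Suppose that $q(x,z)>0$. Apply (5.7) to $a=(m,m,z)$ and use $\Phi(a)\le H(0;m\mathbf 1)$. For almost every $m\in(z,y]$ this gives
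$$\psi(m)\ge G(m,z)+S(m-z).\tag{5.8}$$

*K($\rho$) holds for small $\rho$.* On the segment from $(z,z)$ to $(m,z)$ we have $G_x\ge H_0-1$, and $H_0=1$ wherever $\sigma'\ge1/2$. Since $0$ is a Lebesgue point of $\sigma'$, we get $G(m,z)\ge\psi(z)-o(m-z)$ uniformly. Now use (5.8) and (5.1).

*W($\rho$) implies K($\min\{2\rho,T\}$).* By (5.8) and continuity, $\psi(m)\ge\underline\psi(z,m)+S(m-z)$ for every $m\in(z,y]$. So the minimum of $\psi$ on $[z,y]$ is attained only at $z$.

*K($\rho$) implies W($\rho$).* Work in a bounded region $-L\le z\le x\le L$, $r\le\rho$. Fix $\ell>0$. Let $E$ be the set of $x\in[-L,L]$ such that $\psi'(x)<0$ but $\psi(m)\le\psi(x)$ for some $m\in(x-\ell,x)$. Then $|E|\to0$ as $\ell\to0$. Put
$$\omega_\epsilon(z,x)=\epsilon(x-z)+2|E\cap[z,x]|,\qquad \Psi_\epsilon=G-\underline\psi+\omega_\epsilon.$$
Let $\epsilon_0\ge0$ be the least number such that $\Psi_{\epsilon_0}\ge0$ at almost every active point. It suffices to show that $\epsilon_0=0$, and then to let $\ell\to0$.

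Suppose that $\epsilon_0>0$. Choose $0<\epsilon<\epsilon_0$ with $2\rho(\epsilon_0-\epsilon)<(u-\frac12)\ell$. We claim that
$$V\Psi_\epsilon\le-\epsilon(q+c)\quad\text{almost everywhere on }\{\Psi_\epsilon<0\}.\tag{5.9}$$
We always have $V\underline\psi\ge0$ and $V\omega_\epsilon\le-\epsilon(q+c)-2q\,1_E(x)$. So (5.5) proves the claim where $qc=0$. Where $qc>0$, K($\rho$) says that the minimum $\underline\psi$ is not attained in $(z,y]$. Three cases remain.

(i) *The minimum is attained at $z$ or at $x$.* On this set $\underline\psi$ agrees with $\psi(z)$ or $\psi(x)$, and so does its gradient almost everywhere. By (5.6), $V\underline\psi\ge\frac32qc$, and (5.9) follows.

(ii) *It is attained at some $m\in(x-\ell,x)$.* Then $x\in E$ by (5.6), and the term $-2q$ absorbs $\frac32qc$.

(iii) *It is attained at some $m\in(y,x-\ell]$.* We show that $\Psi_\epsilon(x,z)>0$. For $2m-x<z'<m$, the point $m$ lies in the left half of $[z',x]$, and $\psi(m)\le\psi(z')$. So K($\rho$) gives $q(x,z')=0$ for almost every such $z'$, while $c(x,z')>0$. By (5.2) and (5.3),
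$$G(x,2m-x)\ge G(x,m)\ge\psi(m)-\omega_{\epsilon_0}(m,x).$$
The last inequality uses the definition of $\epsilon_0$ and continuity in the second variable. For generic $m'$ near $m$ we also have $G(m',z)\ge\psi(m)-\omega_{\epsilon_0}(z,m')$. Apply (5.4) at $m'$ and let $m'\to m$. This gives
$$\Psi_{\epsilon_0}(x,z)\ge S(x-m)\ge(u-\tfrac12)\ell.$$
Hence $\Psi_\epsilon(x,z)>0$, and (5.9) is proved.

Now put $\varphi=\max\{-\Psi_\epsilon,0\}$. It vanishes on the diagonal and is Lipschitz in $z$. In $x$ it is the sum of a Lipschitz function and a nonincreasing one. Therefore
$$\int_z^{x'}\varphi_x\,dx\ge\varphi(x',z)\ge0,\qquad \int_{z'}^x\varphi_z\,dz=-\varphi(x,z')\le0.$$
Since $q$ is nonincreasing in $x$ and $c$ is nondecreasing in $z$, the layer-cake formula gives $\iint V\varphi\le0$. But (5.9) says that $V\varphi\ge\epsilon(q+c)1_{\{\varphi>0\}}$ almost everywhere. So $\varphi=0$ at almost every active point. This contradicts the minimality of $\epsilon_0$.

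Finitely many doublings of $\rho$ now give W($T$).

### Step 5. Proof of Proposition 8

Let $0<\operatorname{lev}a\le T$.

**Case A: $a_0-a_1\ge a_1-a_2$.** By continuity we may take $a$ generic. Replace the wall by the surface of points $(r;x,y,\max\{z,a_2\})$ with $y\ge a_1$, and make the same replacement in the definition of $R$. Nothing changes where $z\ge a_2$. Where $z<a_2$ the surface lies in face $0$, and there we put $q=0$. The formulas (5.2) and (5.3), and the monotonicity of $\hat c$, hold with the same proofs.

At a generic active point of this surface,
$$G(x,z)\ge\Phi(b(m))-\tfrac32m\quad\text{for some }m\in J(a)\cap[z,x].\tag{5.10}$$
For $z\ge a_2$ this is W($T$). For $z<a_2$ we have $c>0$ and $q=0$, so $G$ does not increase as $z$ is raised to $\min\{a_2,x\}$. There we apply W($T$), or else we have reached level $0$. Since $|m-y|\le r$, (5.10) and (5.1) give
$$\hat H-x-p_1y\ge\min_{J(a)}\big[\Phi(b(m))-p\cdot b(m)\big].\tag{5.11}$$

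Follow the line $y=a_1$ from level $0$, where (5.11) is trivial, up to $a$. The derivative in $r$ of the left side is $-\hat c-q$, which is nonnegative at inactive points. Its singular part is also nonnegative. So (5.11) holds at $a$. Finally, $\Phi(a)\ge\hat H(a)$ by Lemma 4(a), and so $\Delta_p(a)\le0$.

**Case B: $a_1-a_2>a_0-a_1$.** Raise $a_2$ for as long as $H$ stays constant, keeping its first argument fixed, but not beyond $a_1-\max\{a_0-a_1,0\}$. This does not decrease the defect. If we reach that bound, we are in Case A or at level $0$.

Otherwise the new point $a$ is a limit of generic points of face $1$ at which $H_2>0$. Step 3 and W($T$) give $m\in J(a)$ with $|m-a_1|\le\operatorname{lev}a$ and
$$\Phi(a)-a_0-a_1/2\ge\Phi(b(m))-b_0(m)-m/2+S(\operatorname{lev}a).$$
By (5.1), $\Delta_p(a)\le0$. ∎

## 6. Trading slope for length

Fix $\pi_0\ge\pi_1\ge\pi_2\ge0$ with $\pi_1>0$ and $\operatorname{lev}\pi=1$. Put $u^*=1/\pi_0$. For $0\le u\le u^*$ consider either of the families
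$$\text{(I)}\quad p(u)=u\pi,\qquad\qquad\text{(II)}\quad p(u)=\mathbf 1-u(\pi_2,\pi_1,\pi_0).$$
In both, $\operatorname{lev}p(u)=u$.

**Lemma 9.** *Let $\tau<T_0\le T$ and $s\ge0$. Let $u:[T_0,T]\to(s,u^*]$ be Lipschitz, with*
$$\frac d{dr}\big[(r-\tau)u(r)\big]=s\,1_{\{\sigma'(r)\ge s\}}\quad\text{almost everywhere.}$$
*Suppose that $\tau$ is a right density point of $\{\sigma'\ge u(T_0)\}$. Then $C(p(u(T_0));\tau,T_0)$ implies $C(p(u(T));\tau,T)$.*

*Proof.* Let $\tau=0$. Note that $u$ is decreasing. We use only the following properties of $\Phi$.

1. $\Phi$ is Lipschitz and satisfies (3.1). For points $b\le b'$ of level $0$, we have $0\le\Phi(b')-\Phi(b)\le\mathbf 1\cdot(b'-b)$.
2. For $0\le\lambda\le u(T_0)$, we have $\Delta_{p(\lambda)}(a)\le o(|J(a)|)$ as $|J(a)|\to0$.
3. For almost every $r$, with $s'=s1_{\{\sigma'(r)\ge s\}}$, every point $e$ of level at most $r$ has a point $e'$ on its $(r-d)$-chain such that $\Phi(e)-\Phi(e')\ge p(s')\cdot(e-e')-o(d)$, uniformly as $d\downarrow0$.

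Property 2 follows from Lemma 7. Property 3 follows from (3.2) and Lemma 7 when $s'>0$. When $s'=0$ it holds with $e'$ the bottom of the chain for (I), and the top for (II).

Replacing $\Phi(a)$ by $a_0+a_1+a_2+\Phi(-a_2,-a_1,-a_0)$ preserves these properties and exchanges (I) with (II). So we treat (I).

Put $w(L)=L+L^2$. Working in a fixed large cube centred at $0$, define
$$\mathcal E(r)=\sup_{0<\operatorname{lev}a\le r}\frac{\max\{\Delta_{u(r)\pi}(a),0\}}{w(|J(a)|)}.$$
This function is Lipschitz on $[T_0,T]$. Indeed, $\Delta_{u\pi}(a)$ is $O(|J(a)|)$-Lipschitz in $u$, and a point of level at least $T_0$ has $|J(a)|\ge T_0$. We have $\mathcal E(T_0)=0$.

Suppose that $\mathcal E(T)>0$. Then there is a generic $r$ with $\mathcal E(r)>0$ and $\mathcal E'(r)>0$. By property 2, the supremum at $r$ is attained at some $a$.

Write $u=u(r)$, and shift the parameter of the chain $b$ of $a$ so that $J(a)=[0,L]$. Let $g(e)=\Phi(e)-u\pi\cdot e-\text{const}$, with the constant chosen so that $\psi(m):=g(b(m))$ has minimum $0$. Then $g(a)=-\mathcal E(r)w(L)$, and (3.1) gives
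$$\psi(m)\ge\mathcal E(r)\big[w(L)-w(m)-w(L-m)\big]=2\mathcal E(r)\,m(L-m).\tag{6.1}$$

Put $A=a-b(0)$ and
$$\theta=u(r-d)-u(r)=(u-s')d/r+o(d).$$
For a sequence $d\to0$, we shall find a point $e=a+O(d)$ of level at most $r-d$, whose chain is part of that of $a$, such that
$$g(e)\le g(a)+\theta\,\pi\cdot A+o(d),\tag{6.2}$$
$$\psi(m)\ge\theta\,\pi\cdot(b(m)-b(0))-o(d)\qquad\text{for }m\in J(e).\tag{6.3}$$
These imply $\Delta_{(u+\theta)\pi}(e)\ge\mathcal E(r)w(L)-o(d)$. So $\mathcal E(r-d)\ge\mathcal E(r)-o(d)$, which contradicts $\mathcal E'(r)>0$.

Call the passage from $e$ to $e'$ in property 3 a *step*. It increases $g$ by at most $(u-s')\pi\cdot(e-e')+o(d)$. Let $a-\eta$ be the bottom of the $(r-d)$-chain of $a$. By convexity of the level, $a-(d/r)A$ has level at most $r-d$. Hence $\eta\le(d/r)A$, and
$$(u-s')\eta_j\le\theta A_j+o(d).\tag{6.4}$$

If $\psi(L)>0$, then (6.1) gives $\psi(m)\gtrsim m$. So (6.3) holds on $[0,L]$, and one step from $a$ gives (6.2).

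Now suppose that $\psi(L)=0$. Put $v_*=\pi\cdot b'(L^-)>0$ and $B=\pi\cdot(b(L)-b(0))$. By (6.1) and property 1,
$$\liminf_{h\downarrow0}\frac{\psi(L-h)}h=(u-\lambda)v_*\qquad\text{for some }\lambda\in[0,u).$$
Take $h\to0$ realizing this lower limit, and choose $d\sim h$ so that
$$\theta B=(u-\lambda)v_*h.$$
Then (6.3) holds on $[0,L-h]$. Away from $L$ this follows from (6.1), and near $L$ from the definition of the lower limit.

Call the passage from $e$ to $e'=e\wedge b(L-h)$ a *cut*. On $[L-h,L]$, the function $\Phi(b(m))-\lambda\pi\cdot b(m)$ is at least its initial value minus $o(h)$. Apply (3.1), and apply property 2 to $e\vee b(L-h)$. This shows that a cut increases $g$ by at most $(u-\lambda)\pi\cdot(e-e')+o(d)$.

Starting from $a$, make one cut and one step. Make the cut first if $\lambda\ge s'$, and the step first otherwise, so that the move with the smaller cost rate comes first. The resulting point $e$ has level at most $r-d$ and $J(e)\subset[0,L-h]$.

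Put $\xi=a-a\wedge b(L-h)$. The two moves together lower coordinate $j$ by at most $\max\{\xi_j,\eta_j\}$. A cut made first lowers it by exactly $\xi_j$. A step made first lowers it by at most $\eta_j$, and cannot raise a coordinate affected by the cut, because such a coordinate has $a_j=b_j(L)$. In either order, therefore,
$$g(e)-g(a)\le\sum_j\pi_j\max\{(u-\lambda)\xi_j,\ (u-s')\eta_j\}+o(d).\tag{6.5}$$

If $a_0\ge a_1$, then $b'$ is nondecreasing, so $B\le v_*L$ and $(u-\lambda)h\le\theta L$. Each nonzero $\xi_j$ equals $h$ and has $A_j=L$. So (6.4) and (6.5) give (6.2).

If $a_0<a_1$, only $j=1$ contributes to (6.5). Here $v_*=\pi_1+\pi_2$ and $B=v_*L+\pi_0A_0$, so
$$\pi_1(u-\lambda)h\le\theta(\pi_1L+\pi_0A_0)=\theta\,\pi\cdot A.$$
With (6.4), this again gives (6.2). ∎

## 7. Proof of the comparison theorem

**Proposition 10.** *Consider family (I), or family (II) with $\pi_2>0$. If $p(u^*)$ is good, then $p(u)$ is good for all $0<u<u^*$.*

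*Proof.* Suppose that $\sigma(r)-\sigma(\tau)\ge u'(r-\tau)$ on $[\tau,T]$, where $u'>u$. Fix a small $\epsilon>0$.

Let $t$ be a Lebesgue point of $\sigma'$ with $\sigma'(t)>0$, and put $s=(1-\epsilon)\sigma'(t)$. Every sufficiently short interval $I=[t,t']$ has the following properties.

- (a) $\sigma(r)-\sigma(t)\ge(1+\epsilon/2)s(r-t)$ on $I$.
- (b) $s\,|I\cap\{\sigma'\ge s\}|\ge(1-2\epsilon)(\sigma(t')-\sigma(t))$.
- (c) $C(p(\lambda);t,t')$ holds for all $0<\lambda\le\min\{s,u^*\}$.

Only (c) needs proof. For the largest $\lambda$, it follows from (a) if $s\ge u^*$. If $s<u^*$, then $p_0(s)<1$, and it follows from Lemma 7 with a threshold strictly between $s$ and $\sigma'(t)$. Smaller values of $\lambda$ follow from Lemma 9, with its parameter $s$ equal to $0$.

By Vitali's covering theorem, finitely many disjoint such intervals in $[\tau,T]$ carry all but $\epsilon$ of the measure $d\sigma$. Assign $s=0$ to the complementary intervals. This partitions $[\tau,T]$ into *pieces*, whose endpoints we call *nodes*. Let $\mu$ have density $s1_{\{\sigma'\ge s\}}$ on each piece. By (b), at every node $r$,
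$$\mu[\tau,r]\ge u'(r-\tau)-O(\epsilon).\tag{7.1}$$

**Claim.** *Let $\tau_1$ be a node, $\tau_1<T_1\le T$ and $0<\lambda\le u^*$. Suppose that $\mu[\tau_1,r]\ge\lambda(r-\tau_1)$ for $r=T_1$ and for every node in $(\tau_1,T_1)$. Then $C(p(\lambda);\tau_1,T_1)$ holds.*

First let $\lambda=u^*$. On a piece $[t,t']$, property (a) gives
$$\sigma(r)-\sigma(\tau_1)\ge(1+\epsilon/2)\big(\mu[\tau_1,t]+s(r-t)\big).$$
The last bracket is affine in $r$, and is at least $\lambda(r-\tau_1)$ at $t$ and at $\min\{t',T_1\}$. So the goodness of $p(u^*)$ applies.

In general we induct on the number of nodes in $(\tau_1,T_1)$. If there are none, use (c). Otherwise let $t$ be the last one, and let $s$ belong to the piece starting at $t$. If $\lambda\le s$, combine the induction hypothesis on $[\tau_1,t]$ with (c) and (3.3).

If $\lambda>s$, define $u(r)$ on $[t,T_1]$ by
$$(r-\tau_1)u(r)=\lambda(T_1-\tau_1)-\mu[r,T_1].$$
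This function decreases to $u(T_1)=\lambda$, and $(r-\tau_1)u(r)\le\mu[\tau_1,r]$. Let $T_0\in[t,T_1]$ be the least point such that $u(T_0)\le u^*$ and $\mu[\tau_1,r]\ge u(T_0)(r-\tau_1)$ at all nodes in $(\tau_1,t]$. The hypothesis of the claim then holds for $(\tau_1,T_0,u(T_0))$. By minimality, one of the following occurs.

- $u(T_0)=u^*$, a case already treated.
- $T_0=t$, and the induction hypothesis applies.
- Equality holds at a node in $(\tau_1,T_0)$. Then the induction hypothesis applies on both sides of that node, and we use (3.3).

In each case $C(p(u(T_0));\tau_1,T_0)$ holds. The first piece has $s\ge u(T_0)$, so $\tau_1$ is a right density point of $\{\sigma'\ge u(T_0)\}$. Lemma 9 now proves the claim.

Finally, choose a node $\tau_1$ minimizing $\mu[\tau,r]-u(r-\tau)$, where $u$ is the number in the proposition. By (7.1), $\tau_1-\tau=O(\epsilon)$. The claim gives $C(p(u);\tau_1,T)$. Let $\epsilon\to0$. ∎

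*Proof of Theorem 6.* By Proposition 8, every $(1,p_1,0)$ is good. By Proposition 10 for family (I), so is every $(p_0,p_1,0)$ with $p_0>p_1>0$. Any $p$ with $1>p_0>p_1>p_2>0$ belongs to a family (II) with $\pi_2>0$ and
$$p(u^*)=\Big(\frac{p_0-p_2}{1-p_2},\ \frac{p_1-p_2}{1-p_2},\ 0\Big).$$
So $p$ is good. ∎

This completes the proof of Theorem 3.

## 8. Hausdorff dimension and sharpness

We use the discrete Frostman lemma from the appendix of [FO]. If a bounded set has Hausdorff content $\mathcal H^s_\infty\ge c$, it contains a $\delta$-separated set of $\gtrsim c\delta^{-s}$ points, with $\lesssim(\rho/\delta)^s$ points in each ball of radius $\rho\ge\delta$.

*Proof of the bound in Theorem 1.* Fix $0<u'<u$, $0<v'<v$ and $d>\dim F$. By countable stability we may work in one chart, with a parameter set $Z$ such that $\mathcal H^{v'}_\infty(Z)>0$ and
$$\mathcal H_\infty^{u'}\{t:(t,f(z,t))\in F\}\ge c>0\qquad(z\in Z).$$

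Cover $F$ by arbitrarily small dyadic squares, using at most $2^{Nd}$ squares of side $2^{-N}$ for each $N$. Pigeonholing twice gives a large $N$ and a set $Z'\subset Z$ with $\mathcal H^{v'}_\infty(Z')\gtrsim N^{-2}$. For each $z\in Z'$, the squares of side $\delta=2^{-N}$ cover a part of $\Gamma_z$ of $u'$-content $\gtrsim N^{-2}$.

The discrete Frostman lemma, followed by rounding, gives sets $P$ and $\Theta(z)$ as in Theorem 3 for $(u',v')$, with $M\sim N^{-2}\delta^{-u'}$. Hence
$$\delta^{-d}\gtrsim N^{-2}\delta^{\epsilon-u'-\alpha_1(u',v')}.$$
Let $N\to\infty$, and then $\epsilon\to0$, $u'\to u$ and $v'\to v$. ∎

*Proof of the bounds in Theorem 2.* For $k=1$ take $f=z\cdot\gamma(t)$. For $k=2$ take $f=z\cdot\gamma^*(t)$, where $\gamma^*=\gamma\times\gamma'$. The curve $\gamma^*$ is nondegenerate, and $\gamma^*,(\gamma^*)'$ span $\gamma^\perp$. So $(f,f_t)$ are bi-Lipschitz coordinates for $\Pi^2_tz$.

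Suppose that $\{t:\dim\Pi^k_tA<s'\}$ has dimension greater than $u$. Take $0<v'<v$ and a compactly supported $v'$-Frostman probability measure $\nu$ on $A$. Covering each projection and pigeonholing as above gives a small $\delta=2^{-N}$ and a $(\delta,u,O(N^2))$-set $\Theta$. For each $t\in\Theta$ there is a Borel set $A_t$ with
$$\nu(A_t)\gtrsim N^{-2},\qquad |\Pi^k_tA_t|_\delta\lesssim\delta^{-s'}.$$

By Fubini's theorem, the points lying in $\gtrsim N^{-2}|\Theta|$ of the sets $A_t$ have $\nu$-measure $\gtrsim N^{-2}$. Choose a $(\delta,v',O(N^2))$-set $P$ among them. Choose $\Theta(z)\subset\{t\in\Theta:z\in A_t\}$ of a common size $M\sim N^{-2}|\Theta|$. Theorem 3 gives
$$|\Theta|\delta^{-s'}\gtrsim M\delta^{\epsilon-\alpha_k(u,v')}.$$
Passing to the limit, $s'\ge\alpha_k(u,v)$.

If $u\le1$ exceeds the bound stated for $e_k(s)$, then $\alpha_k(u,v)\ge s$. Taking a countable union over $s'<s$ gives $e_k(s)\le u$. ∎

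*Sharpness.* We use lattice examples of the kind in [W1] and [GHORT]. Let $N_i$ increase sufficiently fast and put $\delta_i=2^{-N_i}$. Define $D_0=\{0\}$ and, for $0<s\le1$,
$$D_s=\{x\in[0,1]:\ \operatorname{dist}(x,2^{-\lceil sN_i\rceil}\mathbb Z)\le\delta_i\ \text{ for all }i\}.$$
Then $\dim D_s=s$ (see [F, Chapter 4]) and $|D_s|_{\delta_i}\lesssim\delta_i^{-s}$. With $p$ as in $(*)$, the set $A=D_{p_0}\times D_{p_1}\times D_{p_2}$ has dimension $v$.

Let $f=z_0+z_1t+z_2t^2$, with $z\in A$ and $t\in D_u$. If $p_0<1$, then $p_j+ju=p_0$ whenever $p_j>0$. So the values of $f$ lie within $O(\delta_i)$ of a progression with spacing $\sim\delta_i^{p_0}$. They are therefore covered by $O(\delta_i^{-p_0})$ intervals of length $\delta_i$, which is also trivially true if $p_0=1$. In the same way, the values of $f_t$ are covered by $O(\delta_i^{-p_1})$ intervals.

Thus $\{(t,f(z,t)):z\in A,\ t\in D_u\}$ is a $(u,v)$-Furstenberg set of dimension at most $u+\alpha_1(u,v)$. For every $t\in D_u$, the images of $A$ under $f$ and $(f,f_t)$ have dimensions at most $\alpha_1(u,v)$ and $\alpha_2(u,v)$. Since $\alpha_k(u,v)<s$ whenever $u$ is below the bound in Theorem 2, that bound is sharp.

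The substitution $t=\tan(\vartheta/2)$, a linear change of $z$, and multiplication by a nonvanishing function of $t$ transfer these examples to sine waves and to small circles on $S^2$.

For circles in the plane, the set $D_u\times\mathbb R$ shows that $u+1$ cannot be exceeded. When $p_2=0$, the example above consists of lines, and an inversion turns them into circles. These two examples cover all $(u,v)$ outside the range $3u<v<3-3u$. ∎
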